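\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newcommand{\sS}{\mathcal{S}}\newcommand{\sE}{\mathcal{E}}\newcommand{\sO}{\mathcal{O}}
\newcommand{\sR}{\mathcal{R}}\newcommand{\sI}{\mathcal{I}}\newcommand{\sN}{\mathcal{N}}
\newcommand{\sL}{\mathcal{L}}\newcommand{\sF}{\mathcal{F}}\newcommand{\fM}{\mathfrak{M}}
\newcommand{\bV}{\mathbb{V}}\newcommand{\bP}{\mathbb{P}}\newcommand{\bA}{\mathbb{A}}
\newcommand{\bQ}{\mathbb{Q}}\newcommand{\bC}{\mathbb{C}}\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}
\title[Subexponential boundedness]{Subexponential Shafarevich boundedness for families of polarized varieties}
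\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every moduli stack with a quasi-finite period map, we show that the families over a curve of fixed genus with $s$ punctures form $\exp(O(s^{1-\eta}))$ classes up to deformation and twisting, for some $\eta>0$. We also extend deformation boundedness for stable minimal models to bases with arbitrary singularities.
\end{abstract}
\maketitle

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus $g$, let $Z\subset C$ consist of $s$ points, and put $C^o=C\setminus Z$. The geometric Shafarevich conjecture, proved by Par\v{s}in \cite{Pa} and Arakelov \cite{Ar}, says that $C^o$ carries only finitely many non-isotrivial smooth families of curves of a given genus at least two. Families with higher-dimensional fibers can deform \cite{Fa}, so one counts deformation classes instead. Their number is finite for abelian varieties \cite{Fa} and for canonically polarized manifolds \cite{BV,KL}. For fibers with semiample canonical bundle see \cite{AT}.

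Shentu \cite{Sh} recently treated Birkar's moduli stack $\mathcal M_{\rm slc}$ of stable minimal models with fixed numerical invariants. A smooth locally closed substack $\sS\subset\mathcal M_{\rm slc}$ is \emph{strictly birationally admissible} if its universal family has a simple normal crossing log birational model, compatibly with passing to fibers \cite[\S4.1]{Sh}. The main theorem of \cite{Sh} states that the morphisms $S\to\sS$ form finitely many deformation classes when the variety $S$ has compact singular locus. That hypothesis goes back to Kov\'acs--Lieblich \cite{KL}. Our first result removes it.

\begin{thm}[Boundedness over any base]\label{A}
Let $\sS\subset\mathcal M_{\rm slc}$ be strictly birationally admissible, and let $S$ be a reduced separated scheme of finite type. There are a scheme $T$ of finite type and a morphism $S\times T\to\sS$ whose restrictions to the closed points of $T$ include every morphism $S\to\sS$. In particular, there are finitely many deformation classes.
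\end{thm}

Our main concern is the number of classes when the base is a curve. Bounds depending only on $g$, $s$ and the type of the fibers are given in \cite{Ca,KL}, and effective ones in \cite{He,HT}. The effective bounds grow at least exponentially in $s$. So does Evertse's bound $2\cdot7^{2s}$ for the simplest target, $\bP^1\setminus\{0,1,\infty\}$ \cite{Ev}. Some exponential growth is unavoidable: for $s\geq1$, a constant abelian scheme has $2^{2g+s-1}$ quadratic twists with distinct monodromies. We show that the growth becomes subexponential once twists are identified.

By a \emph{moduli stack} we mean a separated Deligne--Mumford stack $\sS$ of finite type whose coarse space $M$ is quasi-projective. A \emph{family} over $C^o$ is a morphism $C^o\to\sS$. Two families are \emph{twists} of each other if they have the same classifying map $C^o\to M$. We say that $\sS$ is \emph{Torelli} if it carries a polarizable integral variation of Hodge structure whose period map is quasi-finite. Put
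\[\chi=2g+s+2.\]

\begin{thm}[Subexponential boundedness]\label{B}
Let $\sS$ be a Torelli moduli stack. There are $c,\eta>0$, depending only on $\sS$, such that for every $(C,Z)$ the families $C^o\to\sS$ form at most
\[\exp\big(c\,(g+1)^{\eta}\,\chi^{1-\eta}\log\chi\big)\]
classes for the equivalence relation generated by deformation and twisting.
\end{thm}

If the monodromy is simple, one recovers finiteness in Shafarevich's original sense away from a fixed closed subset, with a polynomial bound. A family \emph{degenerates} at $z\in Z$ if its classifying map to $M$ does not extend across $z$.

\begin{thm}[Polynomial finiteness]\label{C}
Let $\sS$ be a normal connected Torelli moduli stack such that the Lie algebra of the Zariski closure of its monodromy group is simple over $\bQ$. There are a dense open substack $\sS^o$ and a constant $c$ with the following property. If $s\geq c(g+1)$, then up to twisting there are at most $s^c$ families $C^o\to\sS$ that meet $\sS^o$ and degenerate at every point of $Z$.
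\end{thm}

The Torelli condition holds for polarized abelian varieties, for polarized K3, Calabi--Yau and hyperk\"ahler manifolds, and for smooth complete intersections of general type \cite{Fl}. Theorem \ref{B} includes all their non-rigid families. Inside $\mathcal M_{\rm slc}$, the condition holds on substacks of smooth pairs $(X,A)$ with $\dim X\geq2$ and $A$ sufficiently ample, whatever the Kodaira dimension of $X$. This follows from Green's local Torelli theorem for $A$ \cite{Gre} and the vanishing of $H^1(T_X(-A))$.

One would like Theorem \ref{B} for every strictly birationally admissible substack, and with a bound polynomial in $s$. We prove neither statement. Our bound is not subexponential when $g$ is comparable to $\chi$.

The proof has two main ingredients. The first is a lower bound that complements the Arakelov inequality (Theorem \ref{slope}). Let $(Y,\Delta)$ compactify a period image with $\bQ$-simple monodromy. Then there is $\mu>0$ such that
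\begin{equation}\label{intro}
\mu_{\min}\big(f^*\Omega_Y(\log\Delta)\big)\geq\mu\deg f
\end{equation}
for all $f:C\to Y$ with $\deg f\geq(g+1)/\mu$ whose image is not in a fixed proper closed subset. The genus condition is needed, since non-rigid curves are Zariski dense in $\mathcal A_n$ for $n\geq2$. We start from Zuo's negativity of Higgs kernels \cite{Zu} and show that a numerical dimension drops wherever the local monodromy is nontrivial. The use of sections with high vanishing at the boundary against curves of low genus appears in \cite{Na,BT}.

The second ingredient is that all curves satisfying (\ref{intro}) solve common differential equations of low order (Theorem \ref{ode}). This adapts the hidden derivative method of Brakensiek--Chen--Putterman--Zhang--Zheng \cite{BCPZZ} for Reed--Solomon codes. We combine it with Demailly's probabilistic estimate for jet differentials \cite{De} and with differentiation along a subvariety as in \cite{EKL}. Counting solutions through their initial values follows Kopparty \cite{Ko} and Jeronimo \cite{Je}.

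Section 2 proves the slope inequality and Section 3 constructs the differential equations. Section 4 deduces the three theorems.

\medskip
\noindent\textbf{Notation and conventions.}
\begin{itemize}
\item We work over $\bC$ and write $K=\bC(C)$. Deformations have connected parameter spaces.
\item The letter $c$ denotes a positive constant that may change from line to line. Constants, including implied ones, never depend on $C$, $Z$ or the family.
\item $\mu_{\min}$ is the least slope of a nonzero quotient bundle. By Riemann--Roch, a bundle of slope $\lambda$ on $C$ has a line subbundle of degree at least $\lambda-g$.
\end{itemize}

\section{Hodge theoretic slope inequality}

\subsection{Equivariant curves}
Passing to a level cover would make the genus comparable to $s$. We therefore work equivariantly and measure everything on $C$.

An \emph{equivariant pair} $(Y,\Delta,G)$ consists of a smooth connected projective variety $Y$ of dimension $n\geq1$, a simple normal crossing divisor $\Delta$, and a finite group $G$ acting faithfully on $(Y,\Delta)$. We require distinct components of $\Delta$ in one orbit to be disjoint, which can be arranged by blowing up strata. Put $U=Y\setminus\Delta$ and $\Omega=\Omega_Y(\log\Delta)$, and fix a very ample line bundle $A$.

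\begin{defn}
A \emph{$G$-curve} is a connected $G$-Galois cover $\pi:C'\to C$, \'etale outside $Z$, with an equivariant morphism $f:C'\to Y$. We require that $f^{-1}\Delta\subset\pi^{-1}Z$ and that no $\gamma\neq1$ fixes $f(C')$ pointwise. Degrees on $C'$ are always divided by $|G|$. We put $\deg f=\deg f^*A$ and
\[\Omega_f=\big((\pi_*f^*\Omega^\vee)^G\big)^\vee.\]
This is a vector bundle on $C$, and $f^*\Omega\subset\pi^*\Omega_f$ with equality outside $\pi^{-1}Z$.
\end{defn}

\subsection{Adjoint variations of Hodge structure}
\begin{assumption}\label{ass}
$\bV$ is a $G$-equivariant polarized integral variation of Hodge structure of weight zero on $U$ with the following properties.
\begin{enumerate}
\item[(i)] $\bV_\bQ$ is an equivariant local system of semisimple Lie algebras with fiber $\fh$. The bracket respects the Hodge structure, and the polarization is minus the Killing form $\kappa$.
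\item[(ii)] The monodromy of $U$ is Zariski dense in the adjoint group of $\fh$, and $\bV_\bQ$ is irreducible as an equivariant local system.
\item[(iii)] $\bV/3\bV$ is constant, and $G$ acts faithfully on its global sections.
\item[(iv)] The period map is generically immersive.
\end{enumerate}
\end{assumption}

By (iii), the local monodromies along $\Delta$ are unipotent. Let $(\sE=\bigoplus\sE^p,\theta)$ be the logarithmic Higgs bundle of the canonical extension. Its formation commutes with pullback. Each $\theta(\xi)$ is a derivation, so $\theta(\xi)=\operatorname{ad}\vartheta(\xi)$ for a generically injective map $\vartheta:\Omega^\vee\to\sE^{-1}$. Since $\theta\wedge\theta=0$, the image of $\vartheta$ lies in $\ker\theta$.

We use the following standard facts \cite{Sc,CKS}. The variation extends across boundary components with trivial monodromy. Near a boundary $\{t_1\cdots t_q=0\}$, the Hodge metric on $\sE$ and its inverse are bounded by a power of $-\log|t_1\cdots t_q|$. The logarithm of the monodromy around $t_1=0$ has Hodge norm $O(1/|\log|t_1||)$, locally uniformly in the other variables.

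The Griffiths line bundle $\bigotimes_p\det F^p$ is big by (iv) \cite{Gri}. For a non-isotrivial variation with unipotent local monodromies on a curve of genus $g'$ with $s'$ punctures, its degree is $O(2g'-2+s')$, with a constant depending on the Hodge numbers \cite{JZ}. For a $G$-curve $f$, let $Z_f\subset Z$ be the set of points where the descent of $f^*\bV$ to $C^o$ has nontrivial monodromy. By (iii), $\pi$ is \'etale outside $Z_f$. Hence every $G$-curve not contained in a fixed proper closed subset satisfies
\begin{equation}\label{arak}
\deg f\leq c\,(g+\#Z_f).
\end{equation}

\begin{thm}\label{slope}
Under Assumption \ref{ass}, there are $\mu>0$ and a dense open set $Y^o\subset Y$ such that
\[\mu_{\min}(\Omega_f)\geq\mu\deg f\]
for every $G$-curve $f$ that meets $Y^o$ and has $\deg f\geq(g+1)/\mu$.
\end{thm}

\subsection{Numerical dimension of Higgs kernels}
Let $X\to Y$ be an equivariant surjection from a smooth connected projective $G$-variety, such that the preimage of $\Delta$ has simple normal crossings. Let $D$ be the union of its components with nontrivial monodromy, and put $X^o=X\setminus D$. Let $L^{-1}$ be a $G$-stable line subbundle of the pullback of $\sE^{-1}$ that is killed by $\theta$. We write $\operatorname{nd}$ for numerical dimension.

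\begin{prop}\label{drop}
The line bundle $L$ is nef. Let $F$ be a component of $D$, or a component of the fixed locus of some $\gamma\neq1$ that meets $X^o$. Then $\operatorname{nd}(L|_F)<\operatorname{nd}(L)$.
\end{prop}

\begin{proof}
\emph{Step 1: Curvature.} Let $\omega_L$ be the curvature form of the Hodge metric on $L|_{X^o}$, and let $v$ be a local frame of $L^{-1}$. Write the flat connection as $\nabla=\nabla^h+\theta+\theta^*$, where $\nabla^h$ is the Chern connection of $\sE$. Since $\theta v=0$, Griffiths' curvature formula gives, up to a positive constant,
\begin{equation}\label{curv}
\|v\|^2\,\omega_L(\xi,\bar\xi)=\|\theta(\xi)^*v\|^2+\|(\nabla^h_\xi v)^\perp\|^2.
\end{equation}
Here $\perp$ denotes the component orthogonal to $v$. Thus $\log\|v\|^2$ is plurisubharmonic. Its absolute value has at most $\log\log$ growth along $D$, so it extends with zero Lelong numbers. Hence $L$ is nef \cite{De92}.

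Potentials bounded below by a $\log\log$ term have full Monge--Amp\`ere mass in a K\"ahler class \cite{GZ}. So for every K\"ahler form $\omega$, with $N=\dim X$,
\[\int_{X^o}(\omega_L+\omega)^N=(L+[\omega])^N.\]
Both sides are polynomial in $\omega$. Therefore $\omega_L$ computes all intersection numbers of $L$ with smooth closed $(1,1)$-forms, and $\nu:=\operatorname{nd}(L)$ is the maximal rank of $\omega_L$. The same holds on every smooth subvariety that meets $X^o$.

\emph{Step 2: A first integral.} Regard $v$ as a vector of type $(-1,1)$ in $\bV_\bC$ and put
\[\mathsf m=\sqrt{-1}\,[v,\bar v]/\kappa(v,\bar v).\]
This is a $G$-invariant real analytic section of the real flat bundle, of Hodge norm at most one. It is nowhere zero, because a nonzero nilpotent operator $\operatorname{ad}v$ is not normal. By (\ref{curv}), the line $\bC v$ is $\nabla$-parallel in the null directions of $\omega_L$. So $\nabla\mathsf m$ vanishes on $\ker\omega_L$.

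On the universal cover of $X^o$, the section $\mathsf m$ becomes an analytic map to $\fh_{\mathbb R}$. Consider the smallest rational subspace whose real span contains its image. It is invariant under the monodromy of $[X^o/G]$. The monodromy of $X^o$ has finite index in that of $U$, so by (ii) this subspace is $\fh$. By analyticity,
\begin{equation}\label{span}
\text{on no open set does $\mathsf m$ take values in a proper subspace defined over $\bQ$.}
\end{equation}

\emph{Step 3: Fixed loci.} Suppose that $\gamma\neq1$ fixes $F$ and that $\omega_L|_F$ has rank $\nu$ at a point $x\in X^o$. Near $x$, the kernel of $\omega_L$ is a foliation, and every nearby leaf meets $F$. In a local flat trivialization, $\gamma$ acts on $\fh$ by a rational automorphism, which is nontrivial by (iii). At points of $F$ it preserves $\bC v$, hence fixes $\mathsf m$. As $\mathsf m$ is constant on leaves, it takes values in $\ker(\gamma-1)$ near $x$. This contradicts (\ref{span}).

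\emph{Step 4: Boundary components.} Let $F$ be a component of $D$. We may assume $\nu<N$. The logarithm of the monodromy around $F$ is $\operatorname{ad}n_F$, where $n_F\neq0$ is rational. Local monodromies commute, so $n_F$ is a single-valued flat section on $\mathcal U\cap X^o$ for some neighborhood $\mathcal U$ of $F$. Put $u=\kappa(n_F,\mathsf m)$. This function has three properties:
\begin{itemize}
\item it tends to zero uniformly along $F$, since $|u|\leq\|n_F\|$;
\item its zero set has measure zero, by (\ref{span});
\item $du\wedge\omega_L^\nu=0$, by Step 2.
\end{itemize}

Put $\Theta=\omega_L^\nu\wedge\omega^{N-\nu-1}$. Let $\rho:\mathbb R\to[0,1]$ be smooth and zero near $0$. The form $\rho(u)\Theta$ is closed and positive, and has finite mass. By the Skoda--El Mir theorem, its extension by zero is a closed current on $\mathcal U$. It vanishes near $F$.

Choose $\psi$ with compact support in $\mathcal U$ and a logarithmic pole along $F$, so that $\beta=[F]-dd^c\psi$ is smooth. On the support of $\rho(u)\Theta$ the function $\psi$ is smooth and $\beta=-dd^c\psi$. Hence $\int\rho(u)\Theta\wedge\beta=0$. Let $\rho$ increase to the indicator function of $\mathbb R\setminus\{0\}$. Dominated convergence and Step 1 give $L^\nu\cdot[\omega]^{N-\nu-1}\cdot F=0$.
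\end{proof}

\subsection{Proof of Theorem \ref{slope}}
We discard the $G$-curves contained in the degeneracy locus of $\vartheta$ or in the exceptional set of (\ref{arak}). Let $\Sigma_0$ be the closure of the set of lines in the generic image of $\vartheta$, inside the bundle of lines in $\sE^{-1}$. Let $L^{-1}$ be the tautological line bundle.

Suppose that $d=\deg f\geq(g+1)/\mu$ and $\mu_{\min}(\Omega_f)<\mu d$. Then $\Omega_f^\vee$ has a line subbundle of degree at least $-2\mu d$. Its image under $\vartheta$ defines an equivariant lift $\tilde f:C'\to\Sigma_0$ with
\begin{equation}\label{bad}
\deg\tilde f^*L\leq2\mu d,\qquad g+1\leq\mu d.
\end{equation}

We claim the following. If $\Sigma\subset\Sigma_0$ is closed, irreducible and dominates $Y$, then for small $\mu$ all such lifts contained in $\Sigma$ lie in a fixed proper closed subset of $\Sigma$. The theorem follows from this by Noetherian induction. If $\Sigma$ is not $G$-stable, the intersection of its translates is such a subset.

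Otherwise let $X\to\Sigma$ be an equivariant log resolution, of dimension $N$. Consider the finitely many subvarieties $F$ in Proposition \ref{drop}, and put $\nu=\operatorname{nd}(L)$. Choose a very ample $H$ on $X$ such that each conormal bundle $N_F^\vee$ embeds in $H|_F^{\oplus\operatorname{codim}F}$. For large $c$, the bundle $L\otimes A^c$ is big on $X$. So outside a proper closed subset our curves lift to $X$, with $\deg\tilde f^*H=O(d)$.

Let $0<\epsilon<\tau<1$ be rational, and let $m$ be large and divisible. Then
\[h^0\big(m(L+\epsilon H)\big)\geq c^{-1}\epsilon^{N-\nu}m^N.\]
By Proposition \ref{drop}, vanishing to order $\tau m$ along $F$ imposes at most
\[c\,(\tau m)^{\operatorname{codim}F}\,h^0\big(F,m(L+2\tau H)\big)\leq c\,\tau^{N-\nu+1}m^N\]
conditions. Given any $B>1$, take $\tau=B\epsilon$ with $\epsilon$ small. Then some nonzero section vanishes to order $\tau m$ along every $F$.

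If $z\in Z_f$, a point of $C'$ over $z$ maps either to $D$ or to a point of $X^o$ fixed by its nontrivial inertia group. In both cases it maps to some $F$. If $\tilde f$ is not contained in the zero divisor of our section, then
\[B\epsilon\,\#Z_f/|G|\leq 2\mu d+O(\epsilon d).\]
For $\mu\leq\epsilon$ this gives $\#Z_f=O(d/B)$. With (\ref{arak}) and (\ref{bad}) we obtain $d=O(\mu d+d/B)$. This is false for large $B$ and small $\mu$, which proves the claim.\qed

\section{Differential equations for equivariant curves}

This section uses no Hodge theory. Choose $t\in K$ of degree $2g+1$ that is finite and unramified at the points of $Z$. Derivatives are taken with respect to $t$.

\begin{thm}\label{ode}
Fix an equivariant pair, a number $\mu>0$ and a $G$-invariant rational function $\phi$ on $Y$. There are a dense open set $Y^o$ and a constant $c$ with the following property. Let $1\leq d\leq\chi$, put $k=\lceil c(\chi/d)^c\rceil$, and assume $d\geq ck(g+1)$. Then there is a nonzero $R\in K[X_0,\dots,X_k]$, of degree at most $k^{ck}$, such that
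\[R\big(\phi\circ f,(\phi\circ f)',\dots,(\phi\circ f)^{(k)}\big)=0\]
for all $G$-curves $f$ that meet $Y^o$ and satisfy $\deg f\geq d$ and $\mu_{\min}(\Omega_f)\geq\mu\deg f$.
\end{thm}

Let $\hat Y\to Y$ be the bundle of complete flags of $\Omega$, of dimension $\hat n$. Let $M_1,\dots,M_n$ be the successive quotients of the tautological flag. We use a small number $\epsilon>0$, to be fixed in Lemma \ref{vanish}. In this section $c$ may depend on $\epsilon$, but the constants in $O(\cdot)$ do not. We take $k$ large in terms of $\epsilon$ and put
\[j_0=\Big\lceil\frac{2\hat n+2}{\epsilon}\Big\rceil,\quad h=\frac{nk(k+1)}2,\quad W=nkh,\quad a=\Big\lceil h\sum_{j=1}^k\frac1j\Big\rceil,\quad b=\lceil\epsilon a\rceil.\]
Note that $b/h\geq\epsilon\log k$.

\subsection{Monomials}
For $m=(m_{ij})_{1\leq i\leq n,\,1\leq j\leq k}$ put $w(m)=\sum jm_{ij}$, $D_i(m)=\sum_jm_{ij}$ and
\[\sigma(m)=W-w(m)+\sum_i|D_i(m)-a|+\sum_i\sum_{j\leq j_0}m_{ij}.\]
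Let $\fM$ be the set of $m\in\mathbb N^{nk}$ with $w(m)\leq W$.

\begin{lem}\label{mono}
For $u\geq0$ and $0\leq q\leq\hat n+1$,
\[\#\{m:w(m)\leq W-u\}\leq e^{1-u/h}\,\#\fM,\qquad
\sum_{m\in\fM,\ \sigma(m)>u}(\sigma(m)+a)^q\leq c\,e^{-u/8h}a^q\,\#\fM.\]
\end{lem}

\begin{proof}
The number of $m$ with $w(m)\leq x$ lies between the volumes of the simplices $\{\xi\geq0,\ w(\xi)\leq x\}$ and $\{\xi\geq0,\ w(\xi)\leq x+h\}$. These are proportional to $x^{nk}$ and $(x+h)^{nk}$. This gives the first inequality. It also shows that the cubes $m+[0,1)^{nk}$, for $m\in\fM$, fill at least a fraction $1/e$ of the simplex $w\leq W+h$.

A uniform point of that simplex is $\xi_{ij}=(W+h)E_{ij}/(jT)$. Here $E_0$ and the $E_{ij}$ are independent exponential variables of mean one, and $T$ is their sum. The variable $T$ is independent of $\xi$. So $\xi_{ij}$ and $W+h-w(\xi)$ are the conditional expectations of $hE_{ij}/j$ and $hE_0$ given $\xi$. By Jensen's inequality, the average of $e^{\sigma/4h}$ over $\fM$ is at most
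\[c\,\mathbb E\exp\frac14\Big(E_0+\sum_i\Big|\sum_j\frac{E_{ij}-1}j\Big|+\sum_i\sum_{j\leq j_0}\frac{E_{ij}}j\Big).\]
This is bounded independently of $k$, because $\mathbb Ee^{\lambda(E_{ij}-1)}\leq e^{\lambda^2}$ for $|\lambda|\leq1/2$. Since $a\geq h$, the second inequality follows.
\end{proof}

We call $m$ \emph{typical} if $\sigma(m)\leq b/2$.

\subsection{Jet differentials}
Let $\sR$ be the sheaf of logarithmic jet differentials of order at most $k$ and of all weights at most $W$ \cite{DL}. Its local sections are polynomials in $d^j\log y_i$ for boundary coordinates $y_i$ and in $d^jy_i$ for the other coordinates. These variables have weight $j$.

On $\hat Y$, replace the variables of order $j$ by linear combinations $x_{1j},\dots,x_{nj}$ adapted to the tautological flag. Order the $x_{ij}$ first by $j$ and then by $i$. A change of chart multiplies $x_{ij}$ by a transition function of $M_i$ and adds a polynomial in earlier variables.

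Choose a very ample $\hat A$ on $\hat Y$ such that $\hat A\otimes K_{\hat Y}^{-1}$ is ample and all $\hat A\otimes M_i^{\pm1}$ are globally generated. Put
\[L=\hat A^b\otimes(\det\Omega)^{-a},\qquad P=H^0(\hat Y,\sR\otimes L).\]
Order the monomials lexicographically, starting from the last variable. This filters $\sR\otimes L$ with successive quotients
\[L_m=\hat A^b\otimes\bigotimes_iM_i^{D_i(m)-a},\qquad m\in\fM.\]
For typical $m$ we have $h^1(L_m)=0$ by Kodaira vanishing, and $h^0(L_m)\geq b^{\hat n}/c$. For every $m$, both $h^0(L_m)$ and $h^1(L_m)$ are $O((\sigma(m)+a)^{\hat n})$. Since $\dim P\geq\sum_m(h^0(L_m)-h^1(L_m))$, Lemma \ref{mono} gives
\begin{equation}\label{dimP}
\dim P\geq a^{\hat n}\,\#\fM/c,\qquad\sum_{m\text{ not typical}}h^0(L_m)\leq c\,k^{-\epsilon/16}\dim P.
\end{equation}
Fix a line bundle $\sN$ of degree $\lceil bd\rceil$ on $C$ and put $\mathbf P=H^0(\sN)\otimes P$. Then
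\begin{equation}\label{dimPP}
\dim\mathbf P\geq d\,a^{\hat n+1}\,\#\fM/c.
\end{equation}

\subsection{Conditions at the punctures}
Fix $z\in Z$ and translate $t$ so that $t(z)=0$. Let $f$ be a $G$-curve and let $z'$ lie over $z$. Let $\gamma$ be the generator of the inertia group at $z'$ given by a positive loop. Near $f(z')$ choose coordinates $y_1,\dots,y_n$ that are eigenfunctions of $\gamma$ and include equations for the components of $\Delta$. Then
\begin{equation}\label{arc}
y_i\circ f=t^{e_i}v_i(t),\qquad e_i\in|G|^{-1}\mathbb N,
\end{equation}
with $v_i$ holomorphic in $t$. There are two cases.
\begin{itemize}
\item For a boundary coordinate we take $v_i(0)\neq0$, and put $\bar e_i=0$ and $\tilde v_i=\log v_i$.
\item For any other coordinate we take $e_i\in[0,1)$, determined by the eigenvalue, and put $\bar e_i=e_i$ and $\tilde v_i=v_i$.
\end{itemize}

Intersect the fixed locus $Y^\gamma$ with the components of $\Delta$ through $f(z')$, and let $F$ be the connected component containing $f(z')$. Locally $F=\{y_i=0:e_i>0\}$. We call $(\gamma,F,e)$ the \emph{type} of $f$ at $z$, and write $|e|=\sum e_i$ and $|\bar e|=\sum\bar e_i$. There are finitely many possibilities for $(\gamma,F)$.

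The bundle $\Omega_f$ is generated at $z$ by the forms $d\log y_i$ and $t^{-e_i}dy_i$ respectively, that is, by the $d\tilde v_i$. Hence
\begin{equation}\label{ages}
\deg\Omega_f=\deg f^*\det\Omega+\sum_z|\bar e_z|,\qquad\sum_z|e_z|=O(\deg f).
\end{equation}
For the second formula, intersect $f$ with $\Delta$ and with a hypersurface of bounded degree that contains the fixed loci of all $\gamma\neq1$ but not $f(C')$.

\begin{lem}\label{local}
If $k\geq c(\chi/d)^c$, there is a subspace $\mathbf P'\subset\mathbf P$ of at least half the dimension with the following property. Take any $Q\in\mathbf P'$, any $z\in Z$ and any type. After the substitution {\rm(\ref{arc})},
\[t^{\,b|e|-a|\bar e|}\,Q\]
is holomorphic in $t^{1/|G|}$, the variables $\tilde v_i^{(j)}$ with $0\leq j\leq k$, and the flag.
\end{lem}

\begin{proof}
The type with $e=0$ imposes no condition. Fix $z$ and another type.

\emph{Step 1: A monomial filtration.} For a jet in a parameter $\tau$, let $\zeta_{ij}$ be the $j$-th derivative at $\tau=0$ of $(1+\tau)^{-e_i}y_i$. For a boundary coordinate, take the derivative of its logarithm instead. The monomials $\zeta^m$, $m\in\fM$, form a local basis of $\sR$. On the jet of $\tau\mapsto f(t+t\tau)$ we have $\zeta_{ij}=t^{j+\bar e_i}\tilde v_i^{(j)}$.

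Let $y^\beta$ run through the monomials in the coordinates that vanish on $F$. Give $y^\beta\zeta^m$ the \emph{value}
\[e\cdot\beta+w(m)+\sum_i\bar e_iD_i(m).\]
Let $\sI_\lambda\subset\sR$ be generated by the monomials of value at least $\lambda$. It consists of the germs that are $O(t^\lambda)$ on the jets above, for all arcs of the given type. So it is a globally defined coherent subsheaf, equal to $\sR$ off $F$. At points where further components of $\Delta$ cross $F$, their equations are boundary coordinates with $e_i=0$.

Filter $\sR/\sI_\lambda$ by the multidegree $(\sum_im_{ij})_j$, then by powers of the ideal of $F$, and then by the value. All three filtrations are intrinsic and monomial. Each graded piece is a direct sum of tensor products of symmetric powers, of total degree $|\beta|+|m|$. The factors are graded pieces of $N_F^\vee$ and eigenbundles of $\Omega|_F$.

Only finitely many factors occur as the type varies. Each embeds, with the same rank, in a sum of copies of a fixed power of $A$. So after pullback to $\hat Y$ and twisting by $L$, each monomial of value less than $\lambda$ contributes
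\[O\big((|\beta|+|m|+a)^{\hat n-\operatorname{codim}F}\big)\]
to an upper bound for $h^0(\hat Y,(\sR/\sI_\lambda)\otimes L)$.

\emph{Step 2: Counting conditions.} Trivialize $\sN$ at $z$ and write $Q=\sum t^lQ_{l,w}$, where $Q_{l,w}\in P$ has weight $w$. In terms of the rescaled jet,
\[Q=\sum_{q\geq-W}t^qQ^{[q]},\qquad Q^{[q]}=\sum_{l-w=q}Q_{l,w}.\]
It suffices to require $Q^{[q]}\in\sI_{a|\bar e|-b|e|-q}\otimes L$ for all $q$. A triple $(q,\beta,m)$ contributes conditions only if
\[0\leq(q+W)+e\cdot\beta<\sigma(m)-b|e|.\]
Also $|m|\leq na+\sigma(m)$. By Step 1 and Lemma \ref{mono}, the number of conditions is at most
\[c\sum_{\sigma(m)>b|e|}(\sigma(m)+a)^{\hat n+1}\leq c\,k^{-\epsilon|e|/8}a^{\hat n+1}\,\#\fM.\]
The sum over all types with $e\neq0$ and all $z$ is at most $c\,s\,k^{-\epsilon/(8|G|)}a^{\hat n+1}\#\fM$. Compare this with (\ref{dimPP}).
\end{proof}

\subsection{Differentiation along a subvariety}
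Choose an affine open set $Y^o\subset U$ that has \'etale coordinates and on which $\phi$ is regular. Its preimage in $\hat Y$ is covered by finitely many charts $\hat U=Y^o\times\bA^{\hat n-n}$. Fix one, with frames for the line bundles above and an affine embedding. Put $J=\hat U\times\bA^{nk}$, with coordinates $x_{ij}$ on the second factor.

Elements of $\mathbf P$ are functions on $J_K$. Each differentiation of a transition function raises its pole order by a bounded amount. So these functions have degree $O(W)$.

Call the \'etale coordinates of $\hat U$ and the $x_{ij}$ with $j\leq j_0$ \emph{low} variables, and the other $x_{ij}$ \emph{high} variables. Let $V\subset J_{\bar K}$ be closed and irreducible. For $Q\neq0$, let $\ord_VQ$ be the least pair $(p,\alpha)$ such that
\[\partial^\lambda\partial^\alpha Q|_V\neq0\quad\text{for some $\lambda$ with $|\lambda|=p$}.\]
Here $\lambda$ is a multi-index in the low variables and $\alpha$ is one in the high variables. We compare $p$ first, and then $\alpha$ lexicographically from the earliest variable.

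A high variable is \emph{free} if its restriction to $V$ is transcendental over the field generated by the low variables and the earlier high variables. Put
\[\varrho_i=\sum_{j:\ x_{ij}\text{ free}}1/j.\]

\begin{lem}\label{good}
Some $Q\in\mathbf P'$ has $\ord_VQ=(p,\alpha)$ with $p=O(b)$ and $D_i(\alpha)\leq a+b-h\varrho_i$ for all $i$.
\end{lem}

\begin{proof}
Take a basis of $\mathbf P'$ adapted to the filtration by $\ord_V$. We show that most of its elements work.

\emph{Step 1: Low variables.} Let $x^m$ be the largest monomial of $Q$. Then $\partial^mQ$ is a nonzero section of $L_m$ over $\hat Y_K$. If $m$ is typical, this section has multiplicity at most $L_m\cdot\hat A^{\hat n-1}=O(b)$ at every point. Moreover $x^m$ has degree at most $b$ in the low variables. Hence $p=O(b)$. So the subspace on which $p$ exceeds this bound has dimension at most $h^0(\sN)\sum_{m\text{ not typical}}h^0(L_m)$. By (\ref{dimP}), this is at most $c\,k^{-\epsilon/16}\dim\mathbf P'$.

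\emph{Step 2: Free variables.} We claim that $\alpha_{ij}=0$ if $x_{ij}$ is free. Choose a derivation of $\bar K(V)$ over $\bar K$ that sends $x_{ij}$ to $1$ and kills the low variables and the earlier high variables. Suppose $\alpha_{ij}>0$, and let $\alpha'$ be obtained by lowering this entry by one. For $|\lambda|=p$, apply the derivation to $\partial^\lambda\partial^{\alpha'}Q|_V=0$. The terms from later variables have smaller order than $(p,\alpha)$, so they vanish. We get $\partial^\lambda\partial^\alpha Q|_V=0$ for all such $\lambda$, a contradiction.

\emph{Step 3: The other high variables.} If $\alpha\geq\beta$ entrywise, then $\partial^\beta Q$ has order $(p,\alpha-\beta)$ and the same leading derivatives on $V$. So the basis elements with $\alpha\geq\beta$ have linearly independent images under $\partial^\beta$. These images have weight at most $W-w(\beta)$ and degree $O(W)$ on $\hat U$. By Lemma \ref{mono} and (\ref{dimP}), the proportion of basis elements with $\alpha\geq\beta$ is therefore at most
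\[c\,k^{\hat n}e^{-w(\beta)/h}.\]

Fix $i$, let $I$ be the set of $j>j_0$ for which $x_{ij}$ is not free, and put $u=j_0/2$. The function $\exp(u\sum_{j\in I}\alpha_{ij}/h)$ is a nonnegative combination of indicator functions of sets $\{\alpha\geq\beta\}$. For independent exponential variables $E_{ij}$, the event $(hE_{ij}/j)\geq\beta$ has probability $e^{-w(\beta)/h}$. So the average of this function over the basis is at most
\[c\,k^{\hat n}\prod_{j\in I}(1-u/j)^{-1}\leq c\,k^{\hat n}\exp\Big(u\sum_{j\in I}1/j\Big).\]
By Step 2 and Markov's inequality, the proportion with $D_i(\alpha)>h\sum_{j\in I}1/j+b$ is at most $c\,k^{\hat n-\epsilon j_0/2}\leq c/k$. Finally, $h\sum_{j\in I}1/j\leq a-h\varrho_i$.
\end{proof}

Let $f$ be as in Theorem \ref{ode}, and put $d_f=\deg f$. Choose a line subbundle of maximal degree in $\Omega_f$, pass to the quotient, and repeat. This gives a complete flag whose successive quotients $\Omega_{f,i}$ have degrees
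\[\delta_i\geq\mu d_f-g\geq\mu d_f/2.\]
By (\ref{ages}), $\delta_i=O(d_f)$. The flag defines a lift $\hat f:C'\to\hat Y$. Again by (\ref{ages}), the bundles $\hat f^*M_i$, and hence $\hat f^*\hat A$, have degree $O(d_f)$. If $\hat f$ meets $\hat U$, then $\hat f$ and the $k$-jet of $f$ define a point $x_f\in J(\bar K)$.

\begin{lem}\label{vanish}
Suppose that the functions $\phi,\phi',\dots,\phi^{(k)}$ on $J$ are algebraically independent on $V$. Then some polynomial of degree $O(W)$ vanishes at all points $x_f\in V$, but not identically on $V$.
\end{lem}

\begin{proof}
By hypothesis, at least $j+1-\hat n-nj_0$ variables of order at most $j$ are free, for each $j\leq k$. Hence $\sum_i\varrho_i\geq\log k-c$, and $h\sum_i\varrho_i\geq a/2$.

Take $Q$ from Lemma \ref{good} and a leading derivative $\partial^\lambda\partial^\alpha Q$ that is nonzero on $V$. It has degree $O(W)$. Suppose that it does not vanish at some $x_f\in V$. Then $Q$ also has order $(p,\alpha)$ at $x_f$.

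We extend the cotangent space of the low variables at $x_f$ to a bundle $\mathcal C$ on $C'$. Outside $\pi^{-1}Z$ we use jets in a local coordinate of $C$. Over $Z$ we use the $\tilde v_i^{(j)}$ with $j\leq j_0$, together with coordinates on the flag variety. The bundle $\mathcal C$ is filtered by line bundles of the forms $\pi^*(\Omega_{f,i}\otimes T_C^j)$, with $j\leq j_0$, and $\hat f^*(M_i\otimes M_{i'}^{-1})$. Their degrees are at most $O(d_f)$.

Once the low variables are fixed, the high ones form a tower of affine line bundles, with cotangent lines $\Omega_{f,i}\otimes T_C^j$. Triangular changes of variables only rescale the leading term. So the leading term of $Q$ at $x_f$ is a well-defined nonzero rational section of
\[\hat f^*L\otimes\Sym^p\mathcal C\otimes\pi^*\Big(\sN\otimes\bigotimes_{i,j}(\Omega_{f,i}\otimes T_C^j)^{\alpha_{ij}}\Big).\]
By Lemma \ref{local}, its order in $t$ over $z\in Z$ is at least $a|\bar e_z|-b|e_z|$. Its other poles lie over the poles and critical points of $t$, and have total degree $O(W(g+1))$. Using (\ref{ages}), $w(\alpha)\leq W$ and Lemma \ref{good}, we find
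\begin{align*}
0&\leq\sum_i\delta_i\big(D_i(\alpha)-a\big)+O(bd_f)+O(W(g+1))\\
&\leq-\tfrac14\mu ad_f+O(\epsilon ad_f)+O(ak(g+1)).
\end{align*}
Now fix $\epsilon$ small in terms of the implied constants. For $d\geq ck(g+1)$ the right side is negative, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{ode}}
Start with $V=J_{\bar K}$. Whenever $\phi,\dots,\phi^{(k)}$ are independent on $V$, cut $V$ with the polynomial of Lemma \ref{vanish} and pass to irreducible components. The process stops after at most $\hat n+nk$ rounds. By B\'ezout's inequality, the points $x_f$ then lie on varieties of total degree $(cW)^{O(k)}\leq k^{ck}$. On each of these, the $\phi^{(j)}$ are algebraically dependent.

The $\phi^{(j)}$ have degree $O(k)$ on $J$. So the images of these varieties in $\bA^{k+1}_{\bar K}$ lie on a hypersurface of degree at most $k^{ck}$. Multiply the equations obtained from the different charts. Since $\phi\circ f\in K$, we may replace the product by a nonzero component with respect to a basis of $\bar K$ over $K$.\qed

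\section{Boundedness of families}

\subsection{Families with few parameters}
Let $\sS$ be an integral moduli stack. Choose a compactification $\bar M\subset\bP^r$ of $M$ whose boundary is the support of an effective Cartier divisor. Choose a form $B$ such that $M^o=\bar M\setminus\{B=0\}$ is a nonempty subset of $M\cap\{X_0\neq0\}$. By \cite[Th\'eor\`eme 6.1]{LMB}, we may assume that its preimage is $\sS^o=[U_0/H]$, where the finite group $H$ acts through a quotient $\bar H$ that acts freely. Put $\phi_l=X_l/X_0$. We write $\bar f:C\to\bar M$ for the classifying map of a family $f$.

\begin{lem}\label{count}
Let $\ell\geq\chi$ and $\delta\geq1$ be integers. Let $\sF$ be a finite set of families that meet $\sS^o$ and have $\deg\bar f\leq\ell$. Suppose that, at some point $p\in C$, the tuples $(\phi_l\circ\bar f)_l$ are regular and their $4\ell$-jets lie in the image of a polynomial map $\Psi$ on $\bA^\nu$ of degree at most $\delta$.

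Then $\sF$ is a union of $(\ell\delta)^{O(\nu+1)}$ parts with the following property. If $f$ and $f'$ lie in one part, then $f$ deforms to a twist of $f'$ over a smooth connected curve $T$, and the classifying map of the deformation extends to $C\times T$.
\end{lem}

\begin{proof}
\emph{Step 1: Recovering the maps.} Fix a line bundle $\sL$ of degree $2\ell$. Every $\bar f$ has the form $[u]$ with $u\in H^0(\sL)^{r+1}$, possibly with base points. For $x\in\bA^\nu$ consider the linear system
\[u_l\equiv\Psi_l(x)u_0\pmod{\mathfrak m_p^{4\ell+1}},\qquad 1\leq l\leq r.\]
For each $f$ choose a point $x$ that gives its jet. At that point the system has a nonzero solution. Every nonzero solution defines $\bar f$, because a nonzero section of $\sL^2$ has only $4\ell$ zeros.

Divide $\sF$ according to the rank of the system. On each part, a general linear combination of the solutions given by Cramer's rule is a polynomial map $x\mapsto u(x)$ of degree $O(\ell\delta)$. It recovers all the $\bar f$ in that part.

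\emph{Step 2: Stratification.} Let $\zeta$ be the canonical section of $\sO_C(Z)$, and put $v=\zeta B(u)$. Divide further according to two numbers: the degree of the base divisor of $u$, and the number of distinct zeros of $v$.

Both are determined by ranks of matrices of size $O(\ell)$. Indeed, let $u_1,\dots,u_q$ be sections of a line bundle $\sL_1$, not all zero, and let $\deg\sL_2=\deg\sL_1+2g$. By the base-point-free pencil trick, the degree of their base divisor is the corank of
\[H^0(\sL_2)^q\longrightarrow H^0(\sL_1\otimes\sL_2).\]
For the second number, apply this to the Wronskians of $v$ with a basis of its complete, very ample linear system. Their base divisor is $\operatorname{div}v-(\operatorname{div}v)_{\rm red}$. In both cases the relevant minors have order $O(\ell)$.

Consider the set of $x$ for which $[u(x)]$ maps to $\bar M$, $v\neq0$, and the two numbers take given values. It is open in a closed set defined by equations of degree $O(\ell^2\delta)$. By B\'ezout's inequality it has at most $(c\ell^2\delta)^\nu$ irreducible components. These components define the parts.

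\emph{Step 3: Lifting to the stack.} Join two points of a component by a smooth connected affine curve $T$ mapping to it. The base divisor has constant degree, so $[u]$ defines a morphism $C\times T\to\bar M$. The zero set $\Sigma$ of $v$ is finite \'etale over $T$. The pullback of the boundary is a union of components of $\Sigma$. Looking at the fiber of $f$, we see that it lies in $Z\times T$.

The complement of $\Sigma$ is a topological fiber bundle over $T$ and maps to $M^o$. Lifting this map to $\sS^o$ means lifting its monodromy from $\bar H$ to $H$. The family $f$ gives such a lift on one fiber. The fundamental group of the total space is a semidirect product of that of the fiber with the free group $\pi_1(T)$. A subgroup of finite index in $\pi_1(T)$ fixes the given lift and maps trivially to $\bar H$. So the lift extends after a finite \'etale base change.

Locally on $M$, the stack is a finite group quotient of a space finite over $M$. By normality of $C\times T$, the lift extends across a point of $\Sigma\cap(C^o\times T)$ exactly when the corresponding torsor has trivial local monodromy. This condition is locally constant along $\Sigma$, and it holds on the fiber of $f$. Hence the lift extends to $C^o\times T$.
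\end{proof}

\begin{lem}\label{initial}
Let $R\in K[X_0,\dots,X_k]$ be nonzero of degree at most $\delta$. Any finite set of solutions $\psi\in K$ of $R(\psi,\dots,\psi^{(k)})=0$ is a union of at most $\delta$ parts with the following property. For general $p\in C$ and every $N\geq1$, the $N$-jets at $p$ of the members of one part lie in the image of a polynomial map on $\bA^{k+2}$ of degree $O(N\delta)$.
\end{lem}

\begin{proof}
Put $R_0=R$, and let $R_{i+1}$ be the derivative of $R_i$ with respect to the last variable $X_j$ occurring in it. Within $\delta$ steps we reach a nonzero element of $K$. So each solution satisfies $R_i=0$ and $R_{i+1}\neq0$ for some $i$.

Differentiating $R_i=0$ expresses $\psi^{(j+1)}$ as a polynomial in $\psi,\dots,\psi^{(j)}$ and $1/R_{i+1}$. Each further differentiation raises the degree by $O(\delta)$. Take the values of these $j+2$ functions at $p$ as parameters.
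\end{proof}

\begin{prop}\label{large}
Under Assumption \ref{ass}, there are a dense open set $Y^o$ and a constant $c$ with the following property. If $c(g+1)(\chi/d)^c\leq d\leq\chi$, then the $G$-curves of degree at least $d$ that meet $Y^o$ induce at most $\chi^{c(\chi/d)^c}$ maps $C\to Y/G$.
\end{prop}

\begin{proof}
It suffices to bound the size of a finite set of such maps. Their degrees are $O(\chi)$ by (\ref{arak}). Take $\sS=[U/G]$ and $\bar M=Y/G$. By Theorem \ref{slope}, we can apply Theorem \ref{ode} to each $\phi_l$. Lemmas \ref{initial} and \ref{count} then divide our set into $(\chi k^{ck})^{O(k)}\leq\chi^{O(k^2)}$ parts.

Consider a deformation of $f$ given by Lemma \ref{count}. Over a small disc $T_0\subset T$ the cover $C'$ is constant. We obtain an equivariant map $C'\times T_0\to Y$ for which the preimage of $\Delta$ lies in $\pi^{-1}Z\times T_0$. Its derivative along $T_0$ at $\tau$ is a section of $\Omega_{f_\tau}^\vee$. Nearby members $f_\tau$ meet $Y^o$ and have the same degree, so this section vanishes by Theorem \ref{slope}. Thus each part consists of a single map to $Y/G$.
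\end{proof}

\subsection{Proof of Theorems \ref{B} and \ref{C}}
Closed substacks of Torelli stacks are Torelli. By Noetherian induction, we may assume that $\sS$ is integral and count only the families that meet a fixed dense open substack $\sS^o$. These families lift to the normalization.

\emph{Step 1: Factoring the period map.} Let $\sS'$ be the minimal connected Galois cover of the normalization on which the variation is constant modulo $3$. A family determines a connected cover $C'\to C$ whose group is a subgroup $G$ of the Galois group. There are finitely many subgroups, so we fix $G$.

Congruence subgroups of level $3$ are neat, so the algebraic monodromy group of $\sS'$ is connected. It is semisimple and normal in the generic Mumford--Tate group \cite{An}. Its Lie algebra is therefore a variation of Hodge structure on $[\sS'/G]$, polarized by minus the Killing form. Decompose it into irreducible rational local systems $\bV_i$. Each is a sum of ideals, and so is a subvariation. Give it the lattice of integral endomorphisms, and let $G_i$ be the image of $G$ acting on $\bV_i/3\bV_i$.

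By \cite[Theorem 1.1]{BBT}, the level $3$ period map of $\bV_i$ factors as a dominant morphism to a quasi-projective variety followed by a closed immersion. Let $U_i$ be a $G_i$-equivariant resolution of that variety, and let $(Y_i,\Delta_i)$ be an equivariant compactification.

The monodromy of $\sS'$ on $\bV_i$ has finite index in that of $U_i$. Both groups are neat, so they have the same Zariski closure. An element of $G_i$ acting trivially on $U_i$ gives a Lie algebra automorphism commuting with the adjoint group. Such an automorphism is the identity, so $G_i$ acts faithfully. Thus $(Y_i,\Delta_i,G_i)$ and $\bV_i$ satisfy Assumption \ref{ass}. After shrinking $\sS^o$, each of our families induces $G_i$-curves $f_i$ that meet the open sets of Proposition \ref{large}.

Suppose that the period maps of all $\bV_i$ are constant on some curve. Then the original variation has finite monodromy on that curve, so it is isotrivial there by the theorem of the fixed part \cite{Sc}. By the Torelli property, $\sS'\dashrightarrow\prod_iY_i$ is therefore generically finite onto its image.

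Choose a finite list $\psi$ of generators of the fields $\bC(Y_i)^{G_i}$. Each coordinate $\phi_l$ of $\bar M$ satisfies a polynomial relation
\begin{equation}\label{rel}
P_l(\phi_l,\psi)=0.
\end{equation}
Shrink $\sS^o$ so that over it the $\psi$ are regular, and neither the leading coefficient of $P_l$ nor $\partial P_l/\partial\phi_l$ vanishes. Comparing poles in (\ref{rel}) and using (\ref{arak}), we get
\begin{equation}\label{degs}
\deg\bar f=O\Big(\sum_i\deg f_i\Big)=O(\chi).
\end{equation}

\emph{Step 2: Theorem \ref{C}.} Here there is only one factor. If $f$ degenerates at every point of $Z$, intersection with the boundary of $\bar M$ gives $s=O(\deg\bar f)=O(\deg f_1)$. If $s\geq c(g+1)$ with $c$ large, Proposition \ref{large} applies with $\chi/d$ bounded. It leaves $s^{O(1)}$ possibilities for $\psi\circ f_1$. By (\ref{rel}), each of them comes from boundedly many classifying maps.

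\emph{Step 3: Theorem \ref{B}.} Let $c_0\geq1$ be a constant for which Proposition \ref{large} holds for all factors. Put
\[x=\frac{\chi}{g+1},\qquad\eta=\frac1{c_0+1},\qquad d=c_0\chi x^{-\eta}.\]
Then $d\geq c_0(g+1)(\chi/d)^{c_0}$. Call $f_i$ \emph{large} if $d\leq\chi$ and $\deg f_i\geq d$. All other $f_i$ have degree $O(d)$, by (\ref{degs}).

Take a finite set of pairwise inequivalent families. Fix the set of large factors and their maps to $Y_i/G_i$. By Proposition \ref{large}, there are $\chi^{O(x^{1-\eta})}\leq\chi^{O(d)}$ choices.

For each remaining factor, the functions $\psi\circ f_i$ are quotients of two sections of a fixed line bundle of degree $O(d+g)=O(d)$. Normalize the denominators to be $1$ at a general point $p$. The $N$-jets of these functions are then polynomials of degree $O(N)$ in $O(d)$ parameters.

Add the values at $p$ of $\phi_l$ and $(\partial P_l/\partial\phi_l)^{-1}$ as further parameters. Implicit differentiation of (\ref{rel}) expresses the $N$-jets of the $\phi_l\circ\bar f$ as polynomials of degree $N^{O(1)}$ in all these parameters. By (\ref{degs}) and Lemma \ref{count}, each choice accounts for $\chi^{O(d)}$ classes. Since $d=c_0(g+1)^\eta\chi^{1-\eta}$, the theorem follows.\qed

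\subsection{Proof of Theorem \ref{A}}
We use the case of curves in Shentu's Arakelov inequality \cite[Theorem 1.3]{Sh}. It gives an embedding $M\subset\bP^r$ such that every family $C^o\to\sS$ satisfies $\deg\bar f\leq c(2g-2+s)$ whenever $2g-2+s\geq0$. In this proof, bounds may depend on $S$.

\emph{Step 1: Classifying maps.} Choose a smooth projectively embedded model $\bar S_i$ of each component of $S$. A family over $S$ gives rational maps $\bar S_i\dashrightarrow\bP^r$. Apply the inequality to general linear curve sections, adding two punctures if necessary. It shows that the pullback of a general hyperplane has degree at most a constant $e$.

Such a divisor is contained, with multiplicities, in a hypersurface section of degree $e$: take cones over its components. So the rational maps are given by $r+1$ sections of $\sO_{\bar S_i}(e)$. They are thus parametrized by a scheme $T$ of finite type.

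Stratify $T$ so that the reduced closure of the union of the graphs in $S\times\bP^r\times T$ is flat over $T$ and its formation commutes with passing to fibers. It is a constructible condition that a fiber lies in $S\times M$ and projects isomorphically to $S$. Stratifying this locus, we obtain a morphism $S\times T\to M$ that includes all classifying maps.

\emph{Step 2: Two finiteness statements.} Let $X\to T$ be separated and of finite type, with reduced fibers. Call a collection of objects on its fibers \emph{bounded} if all of them occur in one family after a base change $T'\to T$ of finite type. By Noetherian induction, it suffices to check this over a dense open subset of an integral $T$, and we may make generically finite base changes.

(a) \emph{Torsors under a finite group $H$ are bounded.} After shrinking $T$, the fibers have constant topological type \cite{Ve}. So each has the same finite number of $H$-torsors as the geometric generic fiber. Spread out the torsors on the latter. They remain pairwise non-isomorphic on general fibers, and therefore exhaust all torsors there.

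(b) \emph{Sections of a finite morphism $X'\to X$ are bounded.} The image of a section over a fiber $X_\tau$ is a reduced union of irreducible components of $X'_\tau$. After base change and shrinking, these components are the fibers of the components of $X'$. There are finitely many unions of components. Shrinking again, each union maps isomorphically to $X$ either on every fiber or on none.

\emph{Step 3: Lifts to the stack.} Choose a finite collection of \'etale morphisms $M_a\to M$ covering $M$, such that $\sS\times_MM_a=[W_a/H_a]$ with $H_a$ finite and $W_a\to M_a$ finite. Put $X_a=(S\times T)\times_MM_a$. A lift to $\sS$ of the classifying map with parameter $\tau$ consists of:
\begin{itemize}
\item an $H_a$-torsor $P_a$ on each $X_{a,\tau}$;
\item an equivariant section of each finite morphism $P_a\times_{M_a}W_a\to P_a$;
\item sections of the finite Isom schemes over the $X_{a,\tau}\times_SX_{b,\tau}$, satisfying the cocycle condition.
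\end{itemize}
The bases of all these torsors and sections are \'etale over $S$, hence reduced. The first data are bounded by (a), and then the second and third by (b). Equivariance and the cocycle condition are constructible. On a reduced stratification of the locus where they hold, the data glue to a morphism $S\times T'\to\sS$. It includes every family over $S$.\qed

\end{document}
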